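# Heegaard genus and bridge number are in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is in NP to decide whether a link in a compact orientable 3-manifold has at most $b$ bridges with respect to some Heegaard surface of genus at most $g$. Consequently the Heegaard genus problem is NP-complete, and the bridge number and tunnel number of every link in $S^3$ can be computed in polynomial space. The main tool is a nondeterministic polynomial-time procedure that cuts a 3-manifold along a normal surface of bounded genus but arbitrarily large weight.

## 1. Introduction

Bachman [Ba] proposed computing the bridge number of a knot by making a bridge sphere almost normal. He obtained an algorithm for hyperbolic knots whose thin position is bridge position, and Coward [Co] obtained one for all hyperbolic knots. Both arguments exclude non-peripheral normal tori, so that only finitely many surfaces need to be examined. This is impossible for satellite knots, and to our knowledge no algorithm was known in general.

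Heegaard genus is computable by work of Johannson [Jo] in the Haken case and Li [Li] in the non-Haken case. Neither gives a complexity bound. Bachman, Derby-Talbot and Sedgwick [BDS] proved that deciding whether the Heegaard genus is at most $g$ is NP-hard. For closed manifolds, membership in NP was known for $g=0$ (Schleimer [Sc], Ivanov [Iv]) and $g=1$ (Lackenby and Schleimer [LS], together with [Iv]).

We prove the following, with no hypothesis of irreducibility or hyperbolicity.

**Theorem A.** *The following problem is in NP.*

*Input: a triangulated compact connected orientable 3-manifold $M$; a partition of its boundary components into $\partial_-M$ and $\partial_+M$; a possibly empty link $L$ in the 1-skeleton, disjoint from $\partial M$; and integers $g,b$ in unary.*

*Question: is there a Heegaard surface $H$ of genus at most $g$, separating $\partial_-M$ from $\partial_+M$, such that $L$ is in bridge position with respect to $H$ and $|H\cap L|\le 2b$?*

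**Corollary.**

1. *Deciding whether a triangulated compact orientable 3-manifold has Heegaard genus at most $g$ is NP-complete.*
2. *Deciding whether a link in $S^3$, given by a diagram, has bridge number at most $b$ is in NP. The same holds for tunnel number.*
3. *All three invariants can be computed in polynomial space, and hence in time $2^{\mathrm{poly}}$.*

Write $Y|S$ for $Y$ cut along $S$. A *sheet* of a surface is a component of its intersection with a tetrahedron. A component of a surface is *almost normal* if all its sheets but one are normal discs. The exceptional sheet is either an octagon, or two normal discs joined by a tube parallel to a subarc of an edge whose interior misses the surface.

Our main new tool is the next theorem. It assumes no bound on the weight of $F$.

**Theorem B.** *There is a nondeterministic polynomial-time algorithm whose input is $(M,L)$ as above and an integer $n$ in unary. Each run either rejects or outputs a triangulated pair $(W,L_W)$. Some components of $\partial W$ are paired, and the others are labelled by the components of $\partial M$. Up to homeomorphisms respecting these data:*

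1. *every output is $(M,L)|F$ for some closed two-sided surface $F$ transverse to $L$;*
2. *$(M,L)|F$ is an output whenever $F$ is closed and two-sided and has at most $n$ components, each normal or almost normal, of genus at most $n$, and meeting $L$ at most $n$ times.*

The certificate never describes $F$. In §3 we show that, outside a region of polynomial complexity, $M$ consists of products $R\times I$ glued to each other in a restricted way, where each $R$ is a subsurface of $F$. In §4 we show that such a manifold is built from Seifert spaces and surface bundles or semibundles, and we certify its structure without knowing the gluing maps. This suffices because $M|F$ does not depend on those maps. Theorem B follows in §5, and Theorem A in §§6–7.

The use of parallel normal discs follows Lackenby [La]. The stabilisation in §3 is analogous to the iterated characteristic subsurfaces of [BCSZ]. Section 6 adapts thin position arguments from [ST, Ru, St, Tho, HS, Ba].

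## 2. Tools

All 3-manifolds are compact, PL and oriented. Triangulations are simplicial unless stated otherwise. "Polynomial" means bounded by a polynomial in the input size.

The *weight* $w(S)$ is the number of points in which $S$ meets the 1-skeleton. A surface is *small* if its weight is at most $2^{\mathrm{poly}}$, so a small normal surface can be guessed in polynomial time. A multicurve in $\partial Y$ is *short* if it is normal and meets each edge at most once. After subdividing, any simplicial multicurve may be treated as short.

We use the following results. Here $Y$ has $t$ tetrahedra.

**(F1) Recognition.** Recognising $S^3$, the ball, $\mathbb{RP}^3$ and the solid torus is in NP [Sc, Iv]. So is recognising product sutured manifolds [La, Theorem 12.1].

**(F2) Fundamental surfaces** [HLP; JT; Ma, §4.1].

- Fundamental normal surfaces have weight $2^{O(t)}$.
- A reducible $Y$ contains an essential sphere that is fundamental or is twice a fundamental projective plane.
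- Let $\Pi\subset\partial Y$ be a subcomplex. Call a properly embedded disc *clean* if it misses $\Pi$, and *essential* if its boundary bounds no disc in $\partial Y-\Pi$. If an irreducible $Y$ contains an essential clean disc, then it contains a fundamental one.
- If $Y$ is irreducible and $\partial$-irreducible, then every connected summand of a connected least-weight two-sided essential surface is incompressible, is $\partial$-incompressible, and has $\chi\le0$.

**(F3) Cutting** [AHT; La, Theorem 9.3; see also HH, Ja]. Let $S$ be a small two-sided normal surface with polynomial Betti numbers. In polynomial time one can find the topological types, orientations and homology classes of its components, and triangulate $Y|S$.

The size of this triangulation is polynomial in $t$ and the Betti numbers, independently of $w(S)$. It is obtained by retriangulating, with prisms, the $I$-bundle between parallel normal discs. The copies of $S$ are subcomplexes, as is any subcomplex of $\partial Y$ that misses $S$. If $\partial S$ is short, we leave the regions meeting $\partial Y$ out of the bundle, and so retain a subdivision of $\partial Y|\partial S$.

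**(F4) Taut surfaces.** Let $Y$ be irreducible and $\partial$-irreducible. A normal surface is *lw-taut* if it has least weight among the taut surfaces in its homology class. The fundamental summands of an lw-taut surface can be oriented so that all their normal sums are lw-taut and homology classes add [TW, Theorem 3.3].

A taut surface in a primitive fibred class is a fibre. Adding an integral class of Thurston norm zero to a fibred class of positive norm gives a fibred class [Thu].

**(F5) Untangling** [MSTW]. Take two systems of disjoint proper arcs on a compact surface, orientable or not, with $m$ arcs in total. There is a homeomorphism, fixing the boundary pointwise, that takes the first system to one crossing the second $O(m^4)$ times.

**Lemma 2.1.** *Let $Y$ be irreducible, and let $S$ be a small two-sided incompressible surface without sphere components. Suppose that an isotopy of $\partial Y$ carries $\partial S$ to a short essential multicurve $\delta$. Then $S$ is isotopic to a small normal surface with boundary $\delta$, by an isotopy that matches the oriented curves in the same way.*

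*Proof.* Consider pushing part of $\partial S$ across an embedded disc or annulus in $\partial Y$, until it runs alongside $\delta$. The push passes each vertex at most once, so it adds a polynomial amount to the weight. At most $2^{\mathrm{poly}}$ pushes across innermost bigons make $\partial S$ disjoint from $\delta$. Polynomially many pushes across annuli then give the required matching.

Now normalise relative to the boundary. Since $\delta$ meets each edge at most once, no normalisation move involves the boundary. ∎

**Lemma 2.2.** *Let $S$ be as in (F3). Let $S'$ be a normal surface of weight $w'$ in $Y|S$, where spherical copies of components of $S$ may be coned off. Suppose that $\partial S'$ can be pushed off the copies of $S$ across bigons and annuli. Then $S'$ is isotopic to a surface in $Y-S$ whose weight in $Y$ is at most $\mathrm{poly}\cdot w'\cdot(w(S)+1)$.*

*Proof.* The surface $S$ cuts the 1-skeleton of $Y$ into at most $w(S)+6t$ arcs. Each is a fibre of the $I$-bundle or an edge path outside it. So each consists of polynomially many straight segments in the new triangulation, and a straightened copy of $S'$ satisfies the bound.

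Push $S'$ radially out of the cones, and push its boundary off the copies of $S$. There are at most $\mathrm{poly}\cdot w'$ normal discs to move and pushes to make. Each adds at most $\mathrm{poly}\cdot(w(S)+1)$ to the weight. ∎

Thus a surface is small if it is built in polynomially many rounds, each of which adds a surface that is small in the cut manifold. We always compute the cut manifold from the original $Y$, so its size does not compound.

**Lemma 2.3.**

1. *$Y$ contains a small normal system of polynomially many spheres such that cutting along them and capping gives an irreducible manifold.*
2. *If $Y$ is irreducible and $\Pi\subset\partial Y$ is a subcomplex, there is a small normal system $D$ of polynomially many clean discs such that $Y|D$ has no essential clean disc.*
3. *If $Y$ is irreducible and every component of a short multicurve $\beta$ bounds a disc, then $\beta$ bounds a small normal system of discs.*

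*Proof.* For (1) and (2), repeatedly add a sphere or disc of the cut manifold supplied by (F2). After each addition, apply Lemma 2.2, normalise, and discard normally parallel duplicates.

Normalisation does not increase weight. It changes the system by isotopies, surgeries and deletions of trivial components, so the new system cuts $Y$ at least as finely as the old one. Hence each round lowers the maximal number of essential cuts that are still possible. Initially this number is $O(t)$, by Kneser finiteness in (1) and by the Euler characteristic of $\partial Y-\Pi$ in (2).

For (3), let $\Pi$ be the union of the boundary edges that miss $\beta$. Every clean normal curve is then a copy of a component of $\beta$. Every component of $\beta$ occurs in $\partial D$, since otherwise it would bound an essential clean disc in $Y|D$. Keep one disc for each component. ∎

## 3. Frames

A *frame* $\mathcal D=(\Sigma,\gamma,Q,\tau)$ consists of the following simplicial data:

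- a closed oriented surface $\Sigma$, and a multicurve $\gamma\subset\Sigma$ of *sutures*;
- a compact subsurface $Q\subset\Sigma-\gamma$, with a free orientation-reversing involution $\tau$;
- a partition of the components of $\Sigma$ into *units*.

Each unit is either a sphere without sutures, or a copy of $\partial(R\times I)$ with sutures $\partial R\times\{\frac12\}$. Here $R$ is a connected orientable surface other than a sphere.

The components of $\Sigma-\gamma$ are *sides*, and those of $\Sigma-(\gamma\cup Q)$ are *free regions*. The frame is *tame* if the fundamental group of each free region has trivial or peripheral image in the fundamental group of its side. In a tame frame, each curve of $\partial Q$ is trivial in its side or parallel to a suture.

A *filling* is an oriented manifold $P$ with $\partial P=\Sigma$, consisting of a ball for each sphere unit and a product $R\times I$ for each other unit. The manifold $P/\tau$ is a *realisation* of $\mathcal D$.

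There may be infinitely many realisations, because the frame does not specify how the two sides of a product are identified. All of them have the same boundary
$$\partial\mathcal D=(\Sigma-\operatorname{int}Q)/\tau ,$$
which contains the disjoint multicurves $\gamma$ and $\delta=\partial Q/\tau$. Conversely, a manifold with boundary $\partial\mathcal D$ is a realisation if it contains a copy of $Q/\tau$, with boundary $\delta$, that cuts it into a filling.

**Proposition 3.1.** *Let $F$ be as in Theorem B(2). There is a tame frame $\mathcal D$ of polynomial size, with a suture in every unit, and a realisation $Y\subset\operatorname{int}M-L$, such that:*

1. *$F\cap Y$ is the union of the middle surfaces $R\times\{\frac12\}$;*
2. *$M$ has a subdivision of polynomial size in which $Y$, $\overline{F-Y}$ and $\delta$ are subcomplexes.*

*Proof.* Thicken $F$ to $F\times I$. Its complement meets the tetrahedra in regions, whose closures we call *chambers*. A *slab* is a chamber that lies between two parallel normal discs and misses $L$. The product structures of the slabs agree along faces and edges. Only polynomially many chambers are not slabs.

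Let $K_0\subset F$ be the union of the sheets adjacent to non-slab chambers, together with one sheet from each component of $F$. Obtain $K_{j+1}$ from $K_j$ by adding every sheet that is joined by a slab to a sheet of $K_j$. Each sheet is adjacent to at most two slabs. Hence $K_j$ has at most $2j+1$ times as many sheets as $K_0$.

Put $K'_0=K_0$. Obtain $K'_{j+1}$ from $K_{j+1}$ by deleting those components that lie in discs in $F-K'_j$, and put $R_j=F-K'_j$. Then $R_{j+1}\subset R_j$. A disc in $R_j$ whose boundary lies in $R_{j+1}$ contains no component of $K'_{j+1}$. So the components of $R_{j+1}$ are $\pi_1$-injective in $R_j$.

Define
$$\xi_j=\sum_R\big(2|\chi(R)|-1+\operatorname{genus}(R)\big),$$
where the sum is over the components $R$ of $R_j$ with $\chi(R)<0$.

Fix such an $R$. The components of $R_{j+1}\cap R$ with $\chi<0$ have total $|\chi|$ at most $|\chi(R)|$, and total genus at most that of $R$. So their contribution to $\xi_{j+1}$ is at most the contribution of $R$ to $\xi_j$. Equality forces there to be exactly one of them, with the same Euler characteristic and genus as $R$. Its complement in $R$ then consists of boundary collars.

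Since $\xi_0$ is polynomial, there is a polynomially bounded $j$ with $\xi_{j+1}=\xi_j$. For this $j$ we have:

$(*)$ Each component of $R_j\cap K_{j+1}$ has trivial or peripheral $\pi_1$-image in $R_j$.

Indeed, in a component of $R_j$ with $\chi<0$ it lies in a disc or a boundary collar. The remaining components of $R_j$ are discs and annuli, for which $(*)$ is automatic.

Let $U$ be the union of $K'_j\times I$, the non-slab chambers, and the slabs adjacent to sheets of $K'_j$. This contains $L\cup\partial M$. Let $Y$ be the exterior of a thin regular neighbourhood of $U$.

The set $U$ meets each slab in a union of interval fibres. Therefore $Y$ is the union of $P=\bar R_j\times I$, where $\bar R_j$ is a compact core of $R_j$, and an $I$-bundle attached along its horizontal boundary $Q\subset\bar R_j\times\partial I$. Let $\tau$ exchange the ends of the fibres. Then $Y\cong P/\tau$. The chambers of $U$ meet $F\times\partial I$ only over $K_{j+1}$, so $(*)$ shows that the frame is tame.

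The set $U$ involves polynomially many sheets and chambers. The curves $\gamma$ run around $K'_j$, and the curves $\delta$ run along the midlines of the vertical rectangles in the frontier of $U$. This gives (2).

Finally, $Q$ is a subsurface of $F\times\partial I$ with polynomially many boundary curves and no closed components. So it has polynomial Betti numbers. Retriangulating $Q/\tau$ relative to $\delta$ gives a frame of polynomial size. ∎

## 4. Certifying realisations

To *add a neck* to a 3-manifold is to remove two interior balls and identify the resulting spheres, reversing orientation. Two manifolds with the same boundary are *equivalent* if both arise from a common manifold by adding $S^3$ components and necks, and the number of necks minus the number of $S^3$ components added is the same for both.

**Proposition 4.1.** *There is a nondeterministic polynomial-time algorithm whose input is a tame frame $\mathcal D$ and a triangulated $Y$ with $\partial Y=\partial\mathcal D$. Some run accepts if $Y$ is a realisation of $\mathcal D$. If some run accepts, then $Y$ is equivalent to a realisation of $\mathcal D$.*

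### 4.1. Removing trivial curves

A tame frame is *reduced* if no curve of $\partial Q$ is trivial in its side.

**Lemma 4.2.** *From a tame frame $\mathcal D$ one can compute in polynomial time a reduced frame $\mathcal D'$, disjoint pairs of discs in $\partial\mathcal D'$, and an integer $k$, with the following property. Every realisation of $\mathcal D$ is obtained from a realisation of $\mathcal D'$ by identifying the paired discs and adding $k$ necks. Every realisation of $\mathcal D'$ occurs in this way. The identification of boundaries is computed too, and does not depend on the realisation.*

*Proof.* Take an innermost trivial curve $c\subset\partial Q$, bounding a disc $D$ in its side.

If $D\subset Q$, delete $D$ and $\tau D$ from $Q$ and record them as a pair. This cuts each realisation along a disc.

Otherwise the interior of $D$ is a free region. Put $c'=\tau(c)$. Then $c'\ne c$, because $\tau$ is free and reverses orientation. Let $A$ be a thin free annulus adjacent to $c'$. Replace $A$ by two discs $D_1,D_2$, where $\partial D_1=c'$. Add $D\cup D_1$ to $Q$, and extend $\tau$ so that it exchanges them.

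For a filling $P$, let $P^+$ be $P$ with a 2-handle attached along $A$. The quotient of $P^+$ by the new involution is $P/\tau$ with a ball attached along the boundary disc $A\cup D$. So it is homeomorphic to $P/\tau$, by a map that takes $D_2$ to $A\cup D$ and fixes the rest of the boundary. We use this map to transport any discs recorded earlier. There are now two cases.

*The curve $c'$ is trivial in its side.* Then the surgery splits off a sphere, which we make a new unit. The manifold $P^+$ is the filling $P\sqcup B^3$ with a neck added, and we increase $k$ by one. Every filling of the new frame arises in this way.

*The curve $c'$ is nontrivial in its side.* Then it is parallel to a suture of a unit $\partial(R\times I)$, and $R$ is not a disc. Delete that suture. The corresponding component of $P^+$ is $\hat R\times I$, where $\hat R\neq S^2$ is $R$ with one boundary curve capped. So $P^+$ is a filling of the new frame.

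Conversely, in any filling of the new frame, $D_1$ and $D_2$ lie on opposite sides of one product. We may choose the product structure so that they are the ends of a vertical cylinder. Removing this cylinder gives a filling of the old frame.

All these moves preserve tameness. Only the last needs comment. There the annulus between $c'$ and the deleted suture becomes part of a disc, the peripheral subgroups at that suture are killed, and all other peripheral subgroups remain peripheral.

Each move removes two curves from $\partial Q$. It changes $\partial\mathcal D$ by at most one surgery, and it changes $Q$ by discs, which we triangulate as cones. So the process takes polynomial time. ∎

### 4.2. The structure of a reduced realisation

Let $X=P/\tau$ realise a reduced frame.

A disc unit misses $Q$. A sphere unit either misses $Q$ or lies entirely in $Q$. These units therefore give components of $X$ that are balls, copies of $S^3$ or copies of $\mathbb{RP}^3$, and the frame tells us which. In all other units $Q$ is incompressible. It follows that $X$ is irreducible.

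Call a product unit *large* if $R$ is neither a disc nor an annulus. The curves $\partial Q$ cut each side of a large unit into peripheral annuli and one central copy of $R$. By tameness, the central copy is a component of $Q$, which we call a *main* component. Every other non-spherical component of $Q$ is an annulus parallel to a suture. So $\tau$ permutes the main components.

Let $\mathcal A\subset X$ be the following system of disjoint two-sided annuli:

- the image of each pair of annuli of $Q$ exchanged by $\tau$;
- a pushed-in copy of each $\tau$-invariant annulus of $Q$;
- for each suture of a large unit, a pushed-in copy of the annulus of $\Sigma$ that contains it and runs between the two main components.

Annuli of the last kind are pushed in furthest. The multicurve $\partial\mathcal A\subset\partial\mathcal D$ depends only on the frame.

Apart from balls, $S^3$ and $\mathbb{RP}^3$, the components of $X|\mathcal A$ are of three kinds:

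- **(a)** solid tori on which the curves $\partial\mathcal A$ are longitudes;
- **(b)** solid tori on which they wind twice, which are neighbourhoods of the Möbius bands of $Q/\tau$;
- **(c)** manifolds $\Phi$ made of large products $R\times I$ glued along entire ends.

In (c), the products form either a cycle, or a chain whose two ends are glued to themselves. Accordingly $\Phi$ is a surface bundle over the circle, or a *semibundle*, meaning a union of two twisted $I$-bundles along their horizontal boundaries. The surface $R$ is a torus or has $\chi<0$. The images of the main components are fibres, and in a semibundle they include both one-sided fibres.

The next two lemmas find the annuli and the fibres in an arbitrary triangulation.

**Lemma 4.3.** *Give $X$ a triangulation of polynomial size in which $\partial\mathcal A$ is short and $\gamma$ is simplicial. Some homeomorphism of $X$, preserving each curve of $\partial\mathcal A$ with its orientation and its two sides, takes $\mathcal A$ to a small normal surface.*

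*Proof.* Let $\Omega$ be the union of the solid tori (a) and (b) with collars of the boundaries of the manifolds $\Phi$. It is Seifert fibred, with fibres parallel to $\partial\mathcal A$, and $\mathcal A$ is vertical. Every component of $\Omega$ meets $\partial X$. Call a boundary circle of the base orbifold a *hole* if it faces some $\Phi$. The tori over holes are incompressible.

We first construct a small system $\mathcal V$ of vertical annuli, with boundary in $\partial X$, that cuts the base into *terminal* regions. These are discs containing at most one hole or cone point in total.

Suppose that a partial system $\mathcal V$ leaves a non-terminal region. Let $X'$ be the component of $X|\mathcal V$ that contains it. Then $X'$ is irreducible and $\partial$-irreducible, and it contains an essential vertical annulus.

Each torus of $\partial X'$ contains a simplicial fibre. By attaching polynomially many tetrahedra, which perform Pachner moves on the boundary, we turn each such torus into a one-vertex torus with a fibre as an edge. This auxiliary triangulation is not simplicial. Each attachment changes the least weight of an essential annulus by at most a polynomial factor, so smallness is unaffected.

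Take a least-weight normal representative of the vertical annulus. Essential normal curves in a one-vertex torus are determined by their slopes. So its boundary misses the fibre edges, and so does the boundary of each of its summands. By (F2), some fundamental summand is an essential annulus or Möbius band bounded by fibres. In the Möbius case, take the frontier of its neighbourhood. This is an essential annulus, because $X'$ is not a solid torus.

We claim that the resulting annulus is isotopic to a vertical annulus in $\Omega$. Make it meet the tori over the holes minimally. A part adjacent to $\partial X'$ has a fibre as a boundary curve, and hence is vertical. If the annulus continued into some $\Phi$, the next part would have a boundary curve parallel to $\partial R$. That part would lift to the cover $R\times\mathbb R$. Since $\chi(R)<0$, it would be boundary-parallel, contradicting minimality.

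Add this annulus to $\mathcal V$ using Lemma 2.2, and normalise. The base has polynomial complexity, so after polynomially many rounds we have the required small system.

Next, remove discs about the cone points and apply (F5) to the arcs beneath $\mathcal A$ and $\mathcal V$. Over the remaining surface, $\Omega$ is the unit circle bundle of the sum of the orientation line bundle and a trivial line bundle. So the homeomorphism given by (F5) lifts to one that is the identity on the boundary. Extend it by the identity to a homeomorphism $h$ of $X$.

The arcs beneath $\mathcal V$ cut those beneath $h(\mathcal A)$ into polynomially many subarcs, each parallel into the outer boundary of a terminal region. So $h(\mathcal A)$ can be isotoped into a neighbourhood of $\mathcal V\cup\partial X$, passing over each point polynomially many times. It is then small. Lemma 2.1 completes the proof. ∎

For $\Phi$ as in (c), let $G_0$ be the image of a main component, chosen to be one-sided if $\Phi$ is a semibundle. If $\Phi$ is a bundle, put $\tilde\Phi=\Phi$. Otherwise let $\tilde\Phi$ be the fibred double cover, with deck transformation $\iota$. This cover is trivial over $\partial\Phi$.

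The preimage $\tilde G_0$ is a connected fibre. Its class $\alpha\in H_2(\tilde\Phi,\partial\tilde\Phi)$ satisfies $\iota\alpha=-\alpha$ in the semibundle case.

**Lemma 4.4.** *Give $\Phi$ a triangulation of polynomial size in which $\partial G_0$ is short. Then $\tilde\Phi$ has a small normal connected fibre $S$, possibly of a different fibration, with the same oriented boundary and Euler characteristic as $\tilde G_0$. In the semibundle case, $\iota[S]=-[S]$.*

*Proof.* Represent classes by their dual cocycles vanishing on a fixed spanning tree. Call a class small if its entries are at most $2^{\mathrm{poly}}$. Small oriented surfaces have small classes. We first find a suitable small class $\alpha'$.

If $R$ is a torus, then $\pi_1\tilde\Phi$ is polycyclic. By Stallings' fibration theorem, every primitive class is then represented by a torus fibre. Cramer's rule gives a small primitive $\alpha'$, anti-invariant if required.

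Now suppose that $d=-\chi(R)>0$. Write an lw-taut representative of $\alpha$ as a sum of fundamental surfaces, as in (F4). All the summands have $\chi\le0$, so at most $d$ of them have $\chi<0$. Thus $\alpha=\alpha_1+\beta$, where $\alpha_1$ is small and $\beta$ lies in a real subspace $V$ spanned by small integral classes of norm zero. The boundary class $\partial\beta=\partial\alpha-\partial\alpha_1$ is small.

By Cramer's rule, $V$ contains a small real class $\beta_1$ with $\partial\beta_1=\partial\beta$, and $V\cap\ker\partial$ has a basis of small integral classes $\eta_i$. Write $\beta-\beta_1=\sum s_i\eta_i$, and put $\eta=\sum\lfloor s_i/2d\rfloor\,\eta_i$. Then $\alpha''=\alpha-2d\eta$ is small.

In the bundle case, put $\alpha'=\alpha''$. In the semibundle case, put
$$\alpha'=\tfrac12(\alpha''-\iota\alpha'')=\alpha-d(\eta-\iota\eta),$$
which is anti-invariant. In both cases $\alpha'$ is small and integral, has norm $d$ and boundary $\partial\alpha$, and is fibred by (F4). It is also primitive. Indeed, a prime dividing $\alpha'$ would divide its norm $d$, and hence would divide $\alpha$.

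Let $S=\sum F_i$ be an lw-taut representative of $\alpha'$, with each $F_i$ fundamental. It is a fibre. By Carathéodory's theorem, $\alpha'=\sum r_i[F_i]$ with rational $r_i\ge0$, where the sum uses only linearly independent classes. By Cramer's rule, $r_i\le2^{\mathrm{poly}}$.

Let $q$ be a common denominator of the $r_i$. By (F4), both $qS$ and $\sum qr_iF_i$ are lw-taut in the class $q\alpha'$, so they have the same weight. Hence $S$ is small. Finally, adjust its boundary by Lemma 2.1. ∎

### 4.3. Proof of Proposition 4.1

Apply Lemma 4.2. Let $\beta\subset\partial Y$ be the multicurve corresponding to the paired discs. Every realisation of $\mathcal D'$ has the same number $s$ of $S^3$ components, and we delete their units. The algorithm now uses (F1) and (F3) as follows.

1. Guess a small normal system of $m$ spheres. Cut along them and cap. Certify that some number $s'$ of the components are $S^3$, and delete these. Check that $m-s'=k-s$. Call the result $Y_0$.
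2. Guess a small normal disc system with boundary $\beta$. Cut along it to get $Y_1$, whose boundary is $\partial\mathcal D'$.
3. Guess a small normal system of annuli $\mathcal A'$ with boundary $\partial\mathcal A$, and check that it is homeomorphic to $\mathcal A$ relative to the boundary. Cut along it. Match the resulting components bijectively with those listed in §4.2, respecting their boundaries.
4. Certify the balls, the copies of $\mathbb{RP}^3$, and the solid tori. Check the winding numbers in (a) and (b) by homology.
5. In each component matched with a bundle, guess a small normal surface $S$ with boundary $\partial G_0$. Check that $S$ is homeomorphic to $G_0$ relative to the boundary, and certify that its complement is a product.
6. For each component matched with a semibundle, guess a connected double cover that is trivial over the boundary. In the cover, guess a small connected two-sided normal surface $S$ bounded by the preimage of $\partial G_0$. Check that $\chi(S)=\chi(R)$ and $\iota[S]=-[S]$, and certify that the complement of $S$ is a product.

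There are only boundedly many successive rounds of cutting, so the running time is polynomial.

*Completeness.* Suppose that $Y$ is a realisation. Then $Y$ is obtained by adding $k$ necks to an irreducible manifold $X_0$, which is a realisation $X$ of $\mathcal D'$ with the paired discs identified.

Use Lemma 2.3(1) in step 1. By uniqueness of prime decomposition, whose proof works relative to the boundary, $Y_0$ is $X_0$ with its $S^3$ components deleted, and $m-s'=k-s$.

Use Lemma 2.3(3) in step 2. By irreducibility, disc systems with boundary $\beta$ are unique up to isotopy. So $Y_1$ is $X$ with its $S^3$ components deleted. Lemmas 4.3 and 4.4 supply the remaining guesses.

*Soundness.* Suppose that a run accepts. We construct a copy of $Q/\tau$ for $\mathcal D'$ in $Y_1$. Its annuli are among the components of $\mathcal A'$. Each $\mathbb{RP}^3$ contains a projective plane with ball complement. In each solid torus of kind (b), the prescribed curve of $\delta$ bounds a Möbius band, which cuts it into a solid torus of kind (a).

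In step 5, the component fibres with fibre $S$. The other curves of $\delta$ occur in the same order in every annulus of the boundary cut along $\partial S$. So they bound parallel fibres, as required.

In step 6, $\pi_1S$ is normal in the fundamental group of the component. The quotient is infinite dihedral, because $\iota[S]=-[S]$. By the Hempel–Jaco theorem [He, Chapter 11], this irreducible component is a semibundle whose one-sided fibres lift to fibres isotopic to $S$.

Its one-sided fibres therefore have the required Euler characteristic, and the required slope and number of curves on each boundary torus. Isotope one of them to have boundary $\partial G_0$. In each complementary boundary annulus, the other curves of $\delta$ occur in the same palindromic order. So they bound the required fibres.

Cutting $Y_1$ along all these surfaces gives balls, and products with solid tori attached along longitudinal annuli parallel to the sutures. This is a filling. So $Y_1$, together with $s$ copies of $S^3$, is a realisation of $\mathcal D'$. By Lemma 4.2 and the check in step 1, $Y$ is equivalent to a realisation of $\mathcal D$. ∎

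## 5. Proof of Theorem B

Guess a subdivision of $M$ of polynomial size. To certify it, specify the subcomplex that replaces each simplex, check the incidences, and certify that each of these subcomplexes is a ball. Then guess:

- a simplicial submanifold $Y\subset\operatorname{int}M-L$, with complement $M_0=\overline{M-Y}$;
- a tame frame $\mathcal D$ with a suture in every unit and with $\partial\mathcal D=\partial Y$;
- a simplicial surface $F_0\subset M_0$, transverse to $L$, with boundary $\gamma$.

For any realisation $X$ of $\mathcal D$, put $M_X=M_0\cup X$. Let $F_X$ be the union of $F_0$ and the middle surfaces of $X$.

Cutting a filling along its middle surfaces leaves a collar of $\Sigma|\gamma$. Hence $M_X|F_X$ is obtained from $M_0|F_0$ by attaching the oriented $I$-bundle over $Q/\tau$ along annuli about $\delta$. **This manifold does not depend on $X$.** Call it $W$. We can triangulate $W$ in polynomial time, together with its arcs, its boundary pairing and its labels.

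Check that $M_X$ is connected and that $F_X$ is two-sided. These conditions are combinatorial and do not depend on $X$. Run the algorithm of Proposition 4.1, and output $W$ if it accepts.

Statement (2) follows from Proposition 3.1.

For (1), $Y$ is equivalent to some realisation $X$. So $M$ and $M_X$ are connected manifolds obtained from one oriented manifold by adding copies of $S^3$ and necks away from $L$, with the same difference in number. Each is therefore the connected sum of the components of that manifold and the same number of copies of $S^2\times S^1$. Thus $(M_X,L)\cong(M,L)$, respecting boundary components. Take $F$ to be the image of $F_X$. ∎

## 6. Almost normal generalised splittings

A *piece* is a connected pair $(C,\lambda)$ constructed as follows. Start with a product $(\partial_-C\times I,\ \text{points}\times I)$ and some balls, each containing at most one unknotted arc. Then attach 1-handles to $\partial_-C\times\{1\}$ and the balls, away from the arcs. The surface $\partial_-C$ may be empty and may contain spheres. Put $\partial_+C=\partial C-\partial_-C$.

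A *compressing disc* misses $\lambda$, and its boundary bounds no disc in $\partial_+C-\lambda$. A *bridge disc* is bounded by an arc of $\lambda$ and an arc in $\partial_+C$.

We use three standard facts (compare [HS]):

- $\partial_-C-\lambda$ is incompressible in $C-\lambda$;
- cutting a piece along a compressing disc gives pieces;
- gluing $\partial_+$ of one piece to a component of $\partial_-$ of another gives a piece.

Let $\Gamma$ be a proper 1-submanifold of a connected 3-manifold $N$ with $\partial N=\partial_-N\sqcup\partial_+N$. Co-orient $\partial_-N$ inwards and $\partial_+N$ outwards. A *generalised splitting* is a closed co-oriented surface $F$ that cuts $(N,\Gamma)$ into pieces and satisfies the following conditions.

- Each component of $F$ is either *thick*, meaning that it is $\partial_+$ of both adjacent pieces, or *thin*, meaning that it lies in $\partial_-$ of both. Each component of $\partial N$ lies in $\partial_-$ of its piece.
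- Each piece is either *lower*, meaning that the co-orientation points in along $\partial_-$ and out along $\partial_+$, or *upper*, meaning the reverse.
- The dual directed graph has no directed cycle.

The two pieces adjacent to a thick component form a *block*. For a union $\Lambda$ of components of $\Gamma$, put
$$e(F)=\chi(F_{\rm thin})-\chi(F_{\rm thick}),\qquad p(F)=|F_{\rm thick}\cap\Lambda|-|F_{\rm thin}\cap\Lambda|.$$

**Lemma 6.1 (amalgamation).** *Given a generalised splitting $F$, there is a Heegaard surface $H$, with $\Gamma$ in bridge position, such that $-\chi(H)=e(F)$ and $|H\cap\Lambda|=p(F)$. No component of $F$ has larger genus than $H$, or more points on $\Lambda$.*

*Proof.* Order the pieces compatibly with the dual graph. This builds $(N,\Gamma)$ from a collar of $\partial_-N$ by attaching handles. The 0- and 3-handles contain at most one unknotted arc, and the 1- and 2-handles miss $\Gamma$.

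Slide the feet of the 1-handles off the 2-handles, and attach all the 0- and 1-handles first. Let $H$ be the resulting top boundary. Counting handles gives the two formulas.

Each component of $F$ arises by compressing the top boundary obtained from some of the 0- and 1-handles. This gives the last statement. ∎

**Proposition 6.2.** *Suppose that the answer in Theorem A is yes, and that $M$ has $t$ tetrahedra. Then $(M,L)$ has a generalised splitting $F$ with $e(F)\le2g-2$ and $p(F)\le2b$, where $p$ counts points on $L$. It has $O(t)$ components, each normal or almost normal in the second barycentric subdivision.*

*Proof.* Pass to that subdivision, in which $L\cup\partial M$ is a full subcomplex. Let $Z$ be the union of $\partial M$, all the vertices, and $L$ minus one open edge from each component. Let $N$ be the exterior of $Z$. Its boundary is a normal surface. Let $\partial_+N$ consist of the components parallel to $\partial_+M$.

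Let $\Gamma$ be the part of the 1-skeleton in $N$, and put $\Lambda=L\cap N$. Then $\Gamma$ consists of arcs. Its exterior is a handlebody, namely a neighbourhood of the dual graph, and every meridian of $\Gamma$ is nontrivial in that handlebody.

Move the ball components of the neighbourhood of $Z$ to the lower side of the given Heegaard surface, and put $\Gamma-\Lambda$ in bridge position. This gives a generalised splitting of $(N,\Gamma)$ with $e\le2g-2$ and $p\le2b$.

Among all such splittings, choose $F$ to minimise the list of numbers
$$2\operatorname{genus}(H)+|H\cap\Gamma|,\qquad H\text{ thick},$$
arranged in non-increasing order and compared lexicographically. Filling the neighbourhood of $Z$ back in makes $F$ a generalised splitting of $(M,L)$. It remains to position $F$ and count its components.

**Step 1: consequences of minimality.** A *lower* or *upper disc* is a compressing or bridge disc on that side of a thick component $H$.

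*(i) The boundaries of a lower disc and an upper disc always meet in $H-\Gamma$.*

Suppose first that $D$ and $E$ are disjoint compressing discs on opposite sides. Replace $H$ by its compressions $H_D$, $H_{D,E}$ and $H_E$, with the middle one thin. This preserves $e$ and $p$, and every new thick component has a smaller number than $H$. This contradicts minimality.

If a disjoint pair includes a bridge disc, replace that disc by the frontier of its neighbourhood, which is a compressing disc. Two bridge discs that share exactly one point of $\Gamma$ cancel, which lowers $|H\cap\Gamma|$. They cannot share two points, because $\Gamma$ has no closed component.

*(ii) No piece is a product between a thick and a thin component.* Otherwise we could delete both components.

*(iii) No thin sphere bounds a ball that meets $\Gamma$ in at most one unknotted arc.* Otherwise we could delete the sphere and everything inside it. By Lemma 6.1, applied to the ball, this increases neither $e$ nor $p$.

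By (iii) and irreducibility, every thin sphere meets $\Gamma$. No sphere meets $\Gamma$ exactly once. So a piece without compressing discs is a product, or a ball with at most one arc. If it were such a ball, the opposite piece would be a ball or a product over a twice-punctured sphere. This is impossible by (ii), since $\partial N$ is nonempty and normal. Hence every piece either has a compressing disc or is a collar of a component of $\partial N$.

In a block with no collar piece, sweep out by copies $H_s$ of $H$, for $0<s<1$, transverse to $\Gamma$. These run from a spine of the lower piece to a spine of the upper piece. Each spine is the union of $\partial_-$ and a graph, and some meridian disc of the graph is a compressing disc.

**Step 2: the thin components.** These are incompressible in $N-\Gamma$, by the following form of the Casson–Gordon lemma [CG; Ba, Theorem 3.1].

Otherwise, an innermost disc argument gives a compressing disc $D$ inside one block. That block has no collar piece. For each generic $s$, some curve of $D\cap H_s$ is essential in $H_s-\Gamma$, because $\partial_-$ of a piece is incompressible in that piece. An innermost such curve on $D$ bounds a lower or an upper disc.

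For $s$ near $0$, these curves miss a lower meridian disc, so by (i) the disc is lower. Similarly, it is upper for $s$ near $1$. But the curves just before and just after a tangency can be made disjoint on $H$. So a change from lower to upper contradicts (i).

The thin components have no bridge discs either. The frontier of a neighbourhood of one would be a compressing disc, unless the component were a sphere excluded by (iii). The usual normalisation therefore makes them normal, by an isotopy preserving $\Gamma$.

**Step 3: choosing a level.** A thick component adjacent to a collar piece is parallel to $\partial N$, and so may be taken to be normal.

For any other thick component, let $\Theta_s$ be the intersection of $H_s$ with the 2-skeleton. Give $s$ a *lower* or *upper label* if some disc on that side has boundary disjoint from $\Theta_s-\Gamma$. Values near $0$ have a lower label, and values near $1$ have an upper label.

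Call $\Theta_s$ *good* if its arcs are normal and its circles in faces are trivial in $H_s-\Gamma$. If it is not good, then an innermost essential circle or an outermost non-normal arc gives a lower or upper disc whose boundary on $H_s$ lies in $\Theta_s$. This boundary can be pushed off the face to either side. The resulting label therefore survives any single tangency.

Suppose that every generic level has exactly one label. Then the label switches at some tangency, and $\Theta_s$ must be good on both sides of it. Normal arcs are determined by their endpoints, so the tangency does not join two different arcs. Thus $\Theta_s$ changes only by isotopy and by trivial circles. Such a change does not affect the labels, which is a contradiction.

So some level $H$ has no label or has both. In either case $\Theta$ is good; in the second case this follows from (i). Remove the trivial circles by an isotopy. Now every essential curve in a sheet is essential in $H-\Gamma$.

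Call a sheet *active* if it contains the boundary curve or arc of a lower or upper disc. If $H$ has no label, then no sheet is active. If it has both, then by (i) exactly one sheet is active, and that sheet has discs on both sides.

**Step 4: the sheets.** We use the classification of normal curves on the boundary of a tetrahedron $\Delta$ [Tho]. Call a curve *long* if its length exceeds $4$. Disjoint long curves are parallel. On each side of a long curve, some subarc of an edge joins two of its points. A long curve either has length $8$ or meets some edge at least three times.

Suppose first that all the sheets of $H$ in $\Delta$ are discs. The outermost long sheet on each side has a bridge disc, and so is active. Hence there is at most one long sheet. It must be an octagon, since three consecutive points on an edge would give bridge discs violating (i).

Now suppose that some sheet is not a disc. Consider the boundary curves of all such sheets. Each innermost disc that these curves cut from $\partial\Delta$ gives a compressing disc, whose boundary is parallel to the corresponding curve. These compressing discs have disjoint boundaries, so by (i) they all lie on one side, say the lower. Their boundaries lie in the active sheet $S$.

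An upper disc $E$ for $S$ must meet all of them. So $E$ is a bridge disc, there are exactly two innermost curves, and the edge arc of $E$ joins them. The interior of this arc misses $H$, so there are no other boundary curves of non-disc sheets. Since the faces contain only normal arcs, innermost disc and outermost arc surgeries move $E$ into $\Delta$.

Boundary-compress $S$ along $E$. The result has connected boundary. If it were not a disc, it would compress in $\Delta$. The compressing curve could be chosen to miss both $E$ and a lower compressing disc, violating (i). Hence $S$ consists of two discs joined by a tube parallel to the edge arc of $E$.

If $\Delta$ also contained a long curve, there would be a bridge disc along a different edge arc. We could choose it to miss the meridian of the tube, and to meet $E$ only in $\Gamma$. This again violates (i). We conclude that $H$ is normal or almost normal.

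**Step 5: counting.** By Kneser finiteness, the thin components fall into $O(t)$ normal isotopy classes.

Consider a block between two normally parallel copies of a thin surface $G$. By (ii) and Step 4, its thick surface consists of two copies of $G$ joined by a tube. So the co-orientations of its two boundary components both point inwards, or both point outwards.

Suppose that four consecutive blocks were of this kind. Delete the two middle thick components, and two of the three intermediate thin components. The result is a generalised splitting. The value of $e$ drops by $4-2\chi(G)\ge0$, and $p$ does not increase. This contradicts minimality.

Thus each class has at most four members. There is at most one more thick component than there are thin components, so $F$ has $O(t)$ components. ∎

## 7. Proof of Theorem A

**Lemma 7.1.** *Deciding whether a connected triangulated pair $(C,\lambda)$, with a chosen boundary component $\partial_+C$, is a piece is in NP.*

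*Proof.* Check that every component of $\lambda$ has an endpoint on $\partial_+C$. Cap off the spheres of $\partial_-C$ that miss $\lambda$; this does not affect the answer. Let $C^\circ$ be the exterior of $\lambda$. Let $R_+$ be the part of $\partial C^\circ$ that lies in $\partial_+C$, and let $R_-$ be the rest.

Guess a small normal disc system with boundary in $R_+$, and cut along it. Count the new copies of the discs as part of $R_+$. Certify that each component is either a ball disjoint from $R_-$, or a product from $R_-$ to $R_+$.

If $(C,\lambda)$ is a piece, then Lemma 2.3(2) with $\Pi=R_-$ supplies such a system.

Conversely, suppose that the test succeeds. Each component of $R_-$ is either an annulus about an arc with both ends on $\partial_+C$, or a component of $\partial_-C$ with tubes attached along arcs. Restoring $\lambda$ turns the corresponding product into a ball with an unknotted arc, or into a product with vertical arcs. Regluing the discs attaches 1-handles. So $(C,\lambda)$ is a piece. ∎

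To prove Theorem A, subdivide twice and run the algorithm of Theorem B, with $n$ a sufficiently large constant multiple of $t+g+b$. Guess which paired surfaces are thick, and guess their co-orientations. Certify by Lemma 7.1 that the components of the output are pieces. Check the remaining, combinatorial, conditions for a generalised splitting, and check that $e\le2g-2$ and $p\le2b$.

If a run accepts, then Theorem B(1) shows that $(M,L)$ has such a generalised splitting. Lemma 6.1 gives the required Heegaard surface.

Conversely, suppose that the answer is yes. Proposition 6.2 gives a surface $F$ with $O(t)$ components. By Lemma 6.1, each has genus at most $g$ and meets $L$ at most $2b$ times. By Theorem B(2), some run outputs $(M,L)|F$ and goes on to accept. ∎

*Proof of the Corollary.* The Heegaard genus is $O(t)$, so we may assume that $g$ is given in unary. Apply Theorem A with $L=\emptyset$, guessing the partition of the boundary. NP-hardness is proved in [BDS].

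From a link diagram, one constructs in polynomial time a triangulation of $S^3$ that contains the link in its 1-skeleton [HLP]. The bridge number is at most the number of crossings plus the number of components, so we may assume that $b$ is given in unary. Apply Theorem A with $g=0$.

The tunnel number is one less than the least genus of a Heegaard splitting of the exterior with all boundary components on one side. So Theorem A applies to it too.

Finally, each invariant is determined by polynomially many NP queries, and $\mathrm{NP}\subseteq\mathrm{PSPACE}$. ∎
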